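\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\Vt}{V_{\mathrm t}}
\newcommand{\Vm}{V_{\mathrm m}}

\begin{document}

\title[Every graph manifold is an end]
{Every graph manifold is an end of a negatively curved $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed aspherical graph $3$-manifold $M$ we construct an eventually warped cusp metric of bounded negative curvature on $\R\times M$. Fujiwara and Shioya treated the case where $M$ is non-positively curved. Together with a theorem of Ontaneda, this classifies the ends of complete $4$-manifolds of finite volume with $-1\le K<0$: every non-empty finite collection of graph manifolds occurs, and nothing else does.

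The construction extends to high dimensional graph manifolds with circle fibers, or with transverse fibers of positive dimension. On the other hand, in each dimension $n\ge4$ we find a graph manifold with torus fibers that is not an end.
\end{abstract}

\maketitle

\section{Introduction and main theorem}

\subsection{Ends of manifolds of negative curvature}

Consider a complete non-compact Riemannian manifold $N$ of finite volume with sectional curvature $-1\le K<0$. By work of Gromov and Schroeder \cite{BGS}, $N$ is the interior of a compact manifold $\bar N$. A closed connected manifold $M$ \emph{appears as an end} if it is diffeomorphic to a component of $\partial\bar N$ for some such $N$. All manifolds and metrics in this paper are smooth.

An end has zero simplicial volume \cite{G}, and an end of dimension at most $4$ is aspherical \cite[Corollary 5]{AP}. In dimension $3$, by geometrization, these two conditions say that $M$ is a \emph{graph manifold}. By this we mean a closed connected aspherical $3$-manifold with no hyperbolic piece in its geometric decomposition. It may be non-orientable, and it may be geometric.

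Several families of graph manifolds are known to appear as ends. They include flat and Nil manifolds \cite{BK,O}, Sol manifolds \cite{NP}, certain circle bundles \cite{F,B}, and the examples of Abresch--Schroeder \cite{AS} and Buyalo \cite{Bu}. The closest result to ours is that of Fujiwara and Shioya \cite{FS}. It concerns graph manifolds whose pieces have the geometry $\HH^2\times\R$ and are glued by isometries, or equivalently, those among them that have a metric with $K\le0$. Many graph manifolds have no such metric \cite{L1}, and the last section of \cite{FS} asks whether Leeb's examples appear as ends. We show that all graph manifolds do.

\subsection{Eventually warped cusp metrics}

Let $B$ be a closed manifold. By a \emph{cusp metric} on $\R\times B$ we shall always mean a complete metric $g$ with the following properties:
\begin{enumerate}
\item $C\le K<0$ for some constant $C$;
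\item $(-\infty,0]\times B$ has finite volume;
\item $g$ is eventually warped, that is, $g=dr^2+e^{2r}g_B$ for all large $r$, where $g_B$ is a fixed metric on $B$.
\end{enumerate}
Such metrics are the input for the following consequence of Riemannian hyperbolization \cite{O}. For this formulation see \cite[Theorem 1.1]{B}, and for the irrelevance of the value of $C$ see \cite[Theorem 1.1]{FS}.

\begin{thm}[Ontaneda]\label{ontaneda}
Let $B$ be a closed manifold, possibly disconnected, which is the boundary of a compact connected manifold. Suppose that $\dim B\le4$, or that the Whitehead groups of its components vanish. If $\R\times B$ has a cusp metric, then $B$ is the boundary of a compact connected manifold whose interior has a complete metric of finite volume with $-1\le K<0$.
\end{thm}

\subsection{Graph manifolds}

Our main theorem has no hypothesis on the gluing maps.

\begin{thm}\label{main}
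For every graph manifold $M$ there is a cusp metric on $\R\times M$.
\end{thm}

\begin{cor}[Classification of ends in dimension four]\label{classification}
Let $B$ be a non-empty closed $3$-manifold, not necessarily connected or orientable. The following are equivalent.
\begin{enumerate}
\item $B$ is the boundary of a compact connected $4$-manifold whose interior has a complete metric of finite volume with $-1\le K<0$.
\item Each component of $B$ appears as an end.
\item Each component of $B$ is aspherical and has zero simplicial volume.
\item Each component of $B$ is a graph manifold.
\end{enumerate}
\end{cor}

In particular every graph manifold is the only end of some such $4$-manifold.

\subsection{High dimensional graph manifolds}\label{sec:def}

A \emph{piece} of dimension $n$ is a manifold $(\HH^p\times\R^q)/\Gamma$ with $p\ge2$, $q\ge0$ and $p+q=n$. Here $\Gamma\subset\Isom(\HH^p)\times\Isom(\R^q)$ is discrete and acts freely, its image in $\Isom(\HH^p)$ is a non-uniform lattice, and the kernel of this projection is cocompact on $\R^q$. We call $q$ the \emph{fiber dimension}. The product of a cusped hyperbolic manifold and a flat torus is an example.

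Let $P$ be a finite disjoint union of $n$-dimensional pieces. Removing small horospherical neighborhoods of the ends leaves a compact manifold $\bar P$. Its boundary $V$ is flat, and the $\R^q$-directions form a parallel distribution $F\subset TV$. Let $\iota$ be an affine involution of $V$ without fixed points. If $M=\bar P/\iota$ is connected, we call it a \emph{high dimensional graph manifold}; compare \cite{FLS}. A component of $V$ preserved by $\iota$ gives a one-sided hypersurface of $M$.

We call a component of $V$ \emph{transverse} if $F\cap\iota_*F=0$ on it. We call it \emph{matched} if $\iota_*F=F$ on it and $\iota$ preserves the lengths of the vectors of $F$. Following \cite{FLS}, $M$ is \emph{irreducible} if all components are transverse.

\begin{thm}\label{high}
Let $M$ be a high dimensional graph manifold whose pieces have positive fiber dimension. Suppose that each component of $V$ is transverse or matched. Then $\R\times M$ has a cusp metric, and the Whitehead group of $\pi_1(M)$ vanishes.
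\end{thm}

\begin{cor}\label{highcor}
Let $M$ be a high dimensional graph manifold.
\begin{enumerate}
\item If all pieces have fiber dimension one, then $M$ appears as an end.
\item If $M$ is irreducible, then it appears as an end if and only if no piece has fiber dimension zero.
\end{enumerate}
\end{cor}

The high dimensional theorem of \cite{FS} assumes isometric gluings and allows adjacent fibers to overlap partially, so neither statement contains the other. Our method also gives a cusp metric for every circle bundle over a closed manifold with $K\le0$ (Corollary \ref{bundles}). For non-torsion Euler class, special cases were obtained in \cite{B}.

\subsection{Manifolds that are not ends}

It is natural to ask whether the condition on the gluing can be dropped from Theorem \ref{high}, and whether conditions (2) and (3) of Corollary \ref{classification} remain equivalent in higher dimensions. Both answers are negative.

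\begin{thm}\label{obstruction}
Let $\Sigma$ be a closed orientable surface of genus at least two, let $m\ge2$, and let $\rho:\pi_1(\Sigma)\to\SL_m(\Z)$ be surjective. Then the torus bundle $M_\rho=(\tilde\Sigma\times T^m)/\pi_1(\Sigma)$ does not appear as an end.
\end{thm}

The manifold $M_\rho$ is aspherical. Shrinking its fibers collapses it with bounded curvature, so its minimal volume, simplicial volume and Euler characteristic are zero. For suitable $\rho$ it is a high dimensional graph manifold. Indeed, choose $j\ge2$ generators of $\SL_m(\Z)$ and a sphere $\Sigma_0$ with $2j$ holes, and glue the boundary components of $\Sigma_0\times T^m$ in pairs, using the generators on the fibers. Thus circle fibers cannot be replaced by $2$-torus fibers in Corollary \ref{highcor}(1).

\section{Proof of Theorem \ref{main} and Theorem \ref{high}}

\subsection{Geometric idea}

We construct a negatively curved metric of finite volume on $(-\infty,0]\times M$ with strictly convex boundary, and then push the boundary to infinity.

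Over each piece we use a \emph{block} in which the fibers shrink exponentially while the base stays large, as in \cite{F,FS}. Two adjacent blocks are joined by a \emph{neck} in which both fibers shrink, at independent rates. The neck is a metric of the kind introduced by Abresch and Schroeder \cite{AS}. We realize it as a convex spacelike graph, which makes its curvature easy to control.

The neck needs the fiber of each piece to be horizontal in the adjacent piece. In general no flat connection achieves this, so we use a connection with curvature. The resulting error is proportional to the length of the fibers, and we make them shrink fast enough for it to be absorbed. Making twisting negligible by scaling the fibers is a familiar device; compare \cite{An,BK}.

We use no construction from \cite{FS}. In the arXiv version of that paper, the blocks are glued along hypersurfaces that do not seem to be totally geodesic, and we could not check the curvature there. Our blocks and necks overlap in open sets.

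\subsection{Curvature formulas}

Throughout, $\chi:\R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We call a metric \emph{regular} on a set if the curvature tensor and each of its covariant derivatives are bounded there.

Let $g=g_0+\sum_{i\ge1}f_i^2g_i$ be a metric on $Z_0\times Z_1\times\dots\times Z_l$, where the $f_i$ are positive functions on $Z_0$. Write the unit bivector of a plane as $\omega=\sum_{i\le j}\omega_{ij}$ with $\omega_{ij}\in TZ_i\wedge TZ_j$. For $i\ge1$ write $\omega_{0i}=\sum_\nu\xi_{i\nu}\wedge e_{i\nu}$, where $(e_{i\nu})_\nu$ is a $g$-orthonormal basis of $TZ_i$. The warped product formulas \cite{BO} give
\begin{equation}\label{warp}
\begin{split}
K(\omega)={}&K_0|\omega_{00}|^2-\sum_{i\ge1,\,\nu}\frac{\Hess f_i(\xi_{i\nu},\xi_{i\nu})}{f_i}\\
&-\sum_{1\le i<j}\frac{\langle\nabla f_i,\nabla f_j\rangle}{f_if_j}|\omega_{ij}|^2
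+\sum_{i\ge1}\frac{K_i-|\nabla f_i|^2}{f_i^2}|\omega_{ii}|^2,
\end{split}
\end{equation}
where $K_i$ is the curvature of $g_i$ on the plane of $\omega_{ii}$. For a function $v$ on $Z_0$ we have
\begin{equation}\label{hess}
\Hess_gv=\Hess_{g_0}v+\sum_{i\ge1}f_i\langle\nabla v,\nabla f_i\rangle\,g_i .
\end{equation}

\begin{lem}\label{graph}
Let $(Z,g)$ have $K\le0$, and let $v$ be a function with $\Hess v>0$ and $|dv|<1$. Then $g-dv^2$ is a Riemannian metric with $K<0$.
\end{lem}

\begin{proof}
This is the metric induced on the graph of $v$ in the Lorentzian product $(Z\times\R,g-dz^2)$. The graph is spacelike, with second fundamental form $\pm H/\sqrt{1-|dv|^2}$, where $H=\Hess v$. By the Gauss equation its curvature tensor $R'$ satisfies
\[
R'(\xi,\zeta,\zeta,\xi)=R(\xi,\zeta,\zeta,\xi)-\frac{H(\xi,\xi)H(\zeta,\zeta)-H(\xi,\zeta)^2}{1-|dv|^2}.
\]
This is negative when $\xi$ and $\zeta$ are independent.
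\end{proof}

The next statement reduces our task to finding a convex boundary.

\begin{prop}\label{extend}
Let $M$ be closed. Suppose that $\Omega\cong(-\infty,0]\times M$ has a regular metric $g$ with $K<0$, of finite volume and with strictly convex boundary, which makes it a complete metric space. Then $\R\times M$ has a regular cusp metric.
\end{prop}

\begin{proof}
Let $\tau$ be the distance to $\partial\Omega$. For a small $\beta>0$, on $\{\tau\le4\beta\}$ we have $g=d\tau^2+g_\tau$ and $\Hess\tau\le0$. Choose a smooth convex non-increasing function of $\tau$ which equals $\log(\beta/\tau)$ for $\tau\le\beta/2$ and vanishes for $\tau\ge4\beta$. It defines a convex function $\phi$ on the interior of $\Omega$. For a $g$-orthonormal pair $e_1,e_2$, the curvature $\hat K$ of $e^{2\phi}g$ satisfies
\[
e^{2\phi}\hat K=K-\sum_{i=1}^2\Hess\phi(e_i,e_i)+\sum_{i=1}^2d\phi(e_i)^2-|d\phi|^2\le K<0 .
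\]
Put $r=-\log\tau$. For large $r$ the metric $\beta^{-2}e^{2\phi}g$ is $dr^2+e^{2r}g_{e^{-r}}$. For $r\ge r_1$ we replace it by
\[
dr^2+e^{2r}g_{\tau(r)},\qquad\tau(r)=\chi(r-r_1)e^{-r}.
\]
Near a point with $r=r_0\ge r_1$, multiply the coordinates of a fixed finite atlas of $M$ by $e^{r_0}$. In these coordinates the metric is $O(e^{-r_0})$-close, in every $C^j$ norm, to a metric of constant curvature $-1$. So if $r_1$ is large, it is regular and negatively curved on $\{r\ge r_1\}$. It equals $dr^2+e^{2r}g_0$ for $r\ge r_1+1$. Outside a neighborhood of $\partial\Omega$ we have only multiplied $g$ by a constant, so the remaining properties are clear.
\end{proof}

\subsection{Metric construction: the blocks}

Fix smooth, positive, convex functions $a,k$ on $\R$ such that
\[
a(s)=k(s)=s\quad(s\ge1),\qquad a(s)=e^s,\quad k(s)=e^{4s}\quad(s\le-2).
\]
They exist because, in both cases, the slope of the chord over $[-2,1]$ lies strictly between the prescribed slopes at its endpoints. Then $k'>0$, $0<a'\le1$ and $a(s)\ge s$. Put $h=\sqrt{1+a^2}$. We have
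\begin{equation}\label{hprop}
0<h'<1,\qquad h''\ge(a')^2/h^3>0,\qquad h(s)>\max\{1,s,k(s)\}.
\end{equation}

A \emph{fibered structure} on a manifold $P$ is a pair $(\gamma,\eta)$ of symmetric $2$-tensors with the following local form. There are coordinates $(x,y)\in\R^p\times\R^q$, with $q\ge1$, in which $\gamma$ is a Riemannian metric of non-positive curvature in the variables $x$, and
\[
\eta=|dy+\alpha|^2
\]
for an $\R^q$-valued $1$-form $\alpha$ in the variables $x$. The structure is \emph{untwisted} where one can take $\alpha=0$. For $\e>0$, the \emph{block metric} on $\R\times P$ is
\begin{equation}\label{block}
g_\e=(1-h'(s)^2)\,ds^2+h(s)^2\gamma+\e^2k(s)^2\eta .
\end{equation}

\begin{prop}\label{blockprop}
Let $Q\subset P$ be compact.
\begin{enumerate}
\item For every $\e$, we have $K<0$ over the untwisted part of $P$.
\item For all sufficiently small $\e$, we have $K<0$ on $(-\infty,3]\times Q$.
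\item For every $\e$, the metric is regular and of finite volume on $(-\infty,3]\times Q$.
\item Where $s>1$, the substitution $s=\sinh r$ gives
\[
g_\e=dr^2+\cosh^2r\,\gamma+\e^2\sinh^2r\,\eta,
\]
and $\Hess s\ge s\,g_\e$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let a dot denote the derivative $w\,d/ds$ with respect to arclength, where $w=(1-h'^2)^{-1/2}$. Since $w\ge1$ and $w'>0$, we have $\dot h\ge h'$, $\dot k\ge k'$, $\ddot h>h''$ and $\ddot k>k''\ge0$. In the untwisted case \eqref{warp} gives
\[
K\le-\min\Bigl\{\frac{\ddot h}h,\ \frac{\ddot k}k,\ \frac{\dot h^2}{h^2},\ \frac{\dot k^2}{k^2}\Bigr\}<0 .
\]
For $s\le-2$ we have $h'=e^{2s}/h$, $h''\ge e^{2s}/h^3$ and $k=e^{4s}$. Hence there is an absolute constant $c>0$ such that, in the untwisted case,
\begin{equation}\label{margin}
K\le-c\,k(s)\qquad\text{for }s\le3 .
\end{equation}

(2) Cover $Q$ by finitely many relatively compact charts as in the definition. Given $s_0\le3$, put $\delta=\e k(s_0)$ and $z=\delta y$. Then $g_\e$ becomes
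\[
g^\delta=(1-h'^2)\,ds^2+h^2\gamma+\frac{k(s)^2}{k(s_0)^2}\,|dz+\delta\alpha|^2 .
\]
The coefficients do not depend on $z$. On $|s-s_0|\le1$, and for $\delta$ in a bounded range, these metrics are uniformly positive definite and their derivatives of each order are bounded independently of $s_0$. Moreover $g^\delta-g^0=O(\delta)$ in $C^2$, uniformly in $s_0$. The metric $g^0$ is an untwisted block metric, so it satisfies \eqref{margin}. At $s=s_0$ we conclude that $K\le(-c+C\e)k(s_0)$, with $C$ independent of $s_0$ and of $\e\le1$.

(3) The charts just used show regularity. The volume element is at most $\e^qh^pk^q\,ds$ times that of $\gamma+\eta$, and this is integrable since $q\ge1$.

(4) The first assertion is a substitution. Differentiating the metrics of the level sets of $r$, we obtain
\[
\Hess(\sinh r)=\sinh r\,\bigl(dr^2+\cosh^2r\,\gamma+\e^2\cosh^2r\,\eta\bigr)\ge s\,g_\e .\qedhere
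\]
\end{proof}

\begin{cor}\label{bundles}
If a closed manifold $M$ has a fibered structure, then $\R\times M$ has a cusp metric. This applies to every circle bundle over a closed manifold with $K\le0$.
\end{cor}

\begin{proof}
For small $\e$, Proposition \ref{extend} applies to $((-\infty,2]\times M,g_\e)$. On a circle bundle, take $\gamma$ from the base and $\eta$ from an $O(2)$-connection.
\end{proof}

\subsection{Metric construction: the neck}\label{sec:neck}

Let $V$ be a closed flat manifold with a parallel splitting $TV=F_1\oplus F_2\oplus F_3$, where $F_1$ and $F_2$ are non-zero. The summands need not be orthogonal. Let $\eta_i$ be a parallel form which is positive definite on $F_i$ and whose kernel is the sum of the other two summands.

Choose a smooth even convex function $\nu$ with $\nu(w)=(1+|w|)/2$ for $|w|\ge1/3$, and put
\[
\mu(x,y)=(x+y)\,\nu\Bigl(\frac{x-y}{x+y}\Bigr)\qquad(x,y>0).
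\]
The function $\mu$ is positive, symmetric, convex and homogeneous of degree one, and $\mu(x,y)=y$ for $y\ge2x$. It follows that it is non-decreasing in each variable. On $\R^2$, with coordinates $(s_1,s_2)$, define
\begin{gather*}
k_1=k(s_1),\qquad k_2=k(s_2),\qquad k_3=\mu(k_1,k_2),\\
v=\sqrt{1+a(s_1)^2+a(s_2)^2},\qquad u=s_1+s_2-v .
\end{gather*}
Since $v>a(s_i)\ge s_i$ and $a'\le1$, we have
\begin{equation}\label{uprop}
u<\min\{s_1,s_2\},\qquad\partial u/\partial s_i>0 .
\end{equation}
The \emph{neck metric} on $\R^2\times V$ is
\begin{equation}\label{neck}
g'_\e=ds_1^2+ds_2^2-dv^2+\e^2\bigl(k_1^2\eta_1+k_2^2\eta_2+k_3^2\eta_3\bigr).
\end{equation}

\begin{prop}\label{neckprop}
The following hold for every $\e>0$.
\begin{enumerate}
\item $g'_\e$ is a Riemannian metric with $K<0$.
\item On each set $\{s_1,s_2\le c\}$ it is regular and of finite volume, and $|du|$ is bounded.
\item On $\{s_2>2h(s_1)\}$, define coordinates $s,\sigma$ by $s_1=s$ and $s_2=h(s)\sinh\sigma$. Then $u=s-h(s)e^{-\sigma}$, and $g'_\e$ is the block metric \eqref{block} for
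\[
\gamma=d\sigma^2+\e^2\sinh^2\sigma\,(\eta_2+\eta_3),\qquad\eta=\eta_1 .
\]
\item Where $s_1,s_2>1$, we have $\Hess u\ge u\,g'_\e$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The metric $g=g'_\e+dv^2$ is locally a multiply warped product with flat fibers over the Euclidean plane. Each $k_i$ is convex, and its gradient is non-zero with non-negative components. So $g$ has $K\le0$ by \eqref{warp}.

The function $\sqrt{1+x^2+y^2}$ has positive definite Hessian and positive partial derivatives for $x,y>0$, while $a'>0$ and $a''\ge0$. Hence $v$ has positive definite Hessian and positive partial derivatives on $\R^2$. By \eqref{hess}, $\Hess_gv>0$. Finally $|dv|_g^2\le1-v^{-2}<1$. Now apply Lemma \ref{graph}.

(2) On this set $v$ and all its derivatives are bounded, so $|dv|_g$ is bounded away from $1$. In particular $|du|$ is bounded. The derivatives of positive order of $\log k_1$ and $\log k_2$ are bounded. The same is true of
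\[
\log k_3=\log k_2+\psi(\log k_1-\log k_2),
\]
because $\psi(w)=\log\mu(e^w,1)$ is linear on each of the half-lines $|w|\ge\log2$. Near a given point, multiply the flat coordinates along $F_i$ by the value of $\e k_i$ at that point. In these charts the metric is uniformly positive definite with uniformly bounded derivatives, so it is regular. Since $F_1$ and $F_2$ are non-zero, the volume is at most a constant times $\iint k(s_1)k(s_2)\,ds_1ds_2$, which is finite.

(3) By \eqref{hprop} we have $s_2>2$ and $k_2=s_2>2k_1$. Hence $k_3=k_2=h\sinh\sigma$ and $v=h\cosh\sigma$. The claim follows from $ds_2^2-dv^2=h^2d\sigma^2-dh^2$.

(4) Here $(s_1,s_2,v)$ is a point of the hyperboloid in the Minkowski space of signature $(+,+,-)$, and $ds_1^2+ds_2^2-dv^2$ is the hyperbolic metric. The restrictions to the hyperboloid of linear functions $l=\langle\cdot,\xi\rangle$ and $l'=\langle\cdot,\xi'\rangle$ satisfy
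\[
\Hess l=l\,g_{\HH^2},\qquad\langle\nabla l,\nabla l'\rangle=\langle\xi,\xi'\rangle+ll' .
\]
The function $u$ corresponds to $\xi=(1,1,1)$. Thus $\Hess u=u\,g_{\HH^2}$ on the base, and $\langle\nabla u,\nabla k_i\rangle=1+uk_i$ for $i=1,2$. As $\mu$ is monotone and homogeneous, Euler's identity gives $\langle\nabla u,\nabla k_3\rangle\ge uk_3$. Now use \eqref{hess}.
\end{proof}

\subsection{Proof of Theorem \ref{high}}

We use the notation of \S\ref{sec:def}. The metrics of $\HH^p$ and $\R^q$ give an untwisted fibered structure $(\gamma,\eta)$ on $P$. The ends of $P$ form a product $(-\infty,0]\times V$, on which
\[
\gamma=dt^2+e^{2t}\gamma_0,\qquad\eta=\eta_0 .
\]
The forms $\gamma_0,\eta_0$ on $V$ are parallel, and $\ker\gamma_0=F$. Write $V=\Vt\sqcup\Vm$ for the transverse and the matched parts. Both are $\iota$-invariant, and either may be empty.

\medskip
\emph{Step 1. A splitting adapted to the gluing.}
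Put $F_1=F$. Put $F_2=\iota_*F$ on $\Vt$ and $F_2=0$ on $\Vm$. Since $\iota$ is affine, the metric
\[
g_V=(\gamma_0+\eta_0)+\iota^*(\gamma_0+\eta_0)
\]
is parallel and $\iota$-invariant. Let $F_3$ be the $g_V$-orthogonal complement of $F_1\oplus F_2$.

Let $\eta_1$ agree with $\eta_0$ on $F_1$ and have kernel $F_2\oplus F_3$. Let $\eta_3$ agree with $g_V$ on $F_3$ and have kernel $F_1\oplus F_2$. Put $\eta_2=\iota^*\eta_1$ on $\Vt$ and $\eta_2=0$ on $\Vm$. Then $\iota$ preserves $\eta_3$, interchanges $\eta_1$ and $\eta_2$ on $\Vt$, and preserves $\eta_1$ on $\Vm$. The form $\gamma_1=\eta_2+\eta_3$ has kernel $F$.

\medskip
\emph{Step 2. Changing the connection and the shape of the cusps.}
Take local affine coordinates $(x,y)$ on $V$ with $F=\ker dx$ and $\eta_0=|dy|^2$. Then $\eta_1=|dy+\ell\,dx|^2$ for a constant matrix $\ell$. On the ends of $P$ we redefine
\[
\eta=|dy+\chi(t+1)\,\ell\,dx|^2 .
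\]
This does not depend on the coordinates: it is the squared length of the image of a vector under a convex combination of the two projections onto $F$, along $\ker\eta_0$ and along $\ker\eta_1$. For $t\le-1$ we have $\eta=\eta_1$, and the structure is untwisted outside $\{-1\le t\le0\}$.

Next we change $\gamma$ slowly, in the manner of \cite{FJ1,L1}:
\[
\gamma=dt^2+e^{2t}\bigl((1-c(t))\gamma_0+c(t)\gamma_1\bigr),\qquad c(t)=\chi(2+t/L).
\]
Near $t=t_0$, in the coordinates $(t-t_0,e^{t_0}x)$, this metric is $O(1/L)$-close in $C^2$ to one of curvature $-1$. We fix $L>1$ so large that it is negatively curved. For $t\le-2L$ we now have $\gamma=dt^2+e^{2t}\gamma_1$ and $\eta=\eta_1$.

On the matched ends, replace $e^t$ on $[-2L-1,-2L]$ by a positive convex function that equals $e^t$ near $-2L$ and equals $e^{-2L}/2$ near $-2L-1$. By \eqref{warp}, $\gamma$ is still non-positively curved. Cut these ends at $t=-2L-1$ and glue by $\iota$. Near the cut, $\gamma$ and $\eta$ are independent of $t$ and $\iota$-invariant, so they descend.

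We obtain a manifold $P^*$ with a fibered structure, whose ends are $(-\infty,0]\times\Vt$. Let $Q$ be the compact set obtained by deleting $\{t<-2L\}$ from these ends. The structure is untwisted outside $Q$.

\medskip
\emph{Step 3. Choice of the constants.}
Define $\sigma_0$ by $\sinh\sigma_0=2$, so that $e^{-\sigma_0}<1/4$. For $\sigma_1>\sigma_0+1$ put
\[
E(\sigma)=\chi(\sigma-\sigma_1)e^{-\sigma},\qquad f(\sigma)=\tfrac12\bigl(e^\sigma-E(\sigma)\bigr).
\]
Thus $f=\sinh\sigma$ for $\sigma\le\sigma_1$, and $f=e^\sigma/2$ for $\sigma\ge\sigma_1+1$. On $[\sigma_1,\infty)$ the functions $E,E',E''$ are $O(e^{-\sigma_1})$. We take $\sigma_1$ so large that $f''>0$ and $0<f'/f<2$ on $[\sigma_0,\infty)$. Step 6 imposes one more lower bound on $\sigma_1$, which is an absolute constant.

Now choose $\e$ so small that Proposition \ref{blockprop}(2) holds for $Q$ and that $\log(2/\e)>\sigma_1+2L+2$. On the ends of $P^*$ put $\sigma=t+\log(2/\e)$, so that $e^t=\e e^\sigma/2$. The set $\{\sigma\le\sigma_1+2\}$ is disjoint from $Q$. On it we replace $\gamma$ by
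\[
d\sigma^2+\e^2f(\sigma)^2\gamma_1,
\]
and we discard $\{\sigma\le\sigma_0\}$. Call the resulting open manifold $P'$. Since $f''>0$, it still has a fibered structure. By Proposition \ref{blockprop}, the metric $g_\e$ on $(-\infty,3]\times P'$ is negatively curved, regular and of finite volume.

\medskip
\emph{Step 4. Attaching the neck.}
Put $\lambda=\sinh\sigma_1$ and
\begin{align*}
D&=\{(s_1,s_2):\ s_1<\lambda h(s_2),\ s_2<\lambda h(s_1)\},\\
D_1&=\{(s_1,s_2):\ 2h(s_1)<s_2<\lambda h(s_1)\}.
\end{align*}
Give $D\times\Vt$ the neck metric \eqref{neck} of the splitting from Step 1. The involution $\hat\iota(s_1,s_2,x)=(s_2,s_1,\iota x)$ is free, and it preserves $g'_\e$ and $u$. Let $\mathcal N$ be the quotient.

By \eqref{hprop}, $D_1\subset D\cap\{s_2>s_1\}$. So $D_1\times\Vt$ embeds in $\mathcal N$. Proposition \ref{neckprop}(3) identifies it isometrically with the open subset $\R\times(\sigma_0,\sigma_1)\times\Vt$ of $\R\times P'$. Let $(W,g)$ be the union of $\mathcal N$ and $\R\times P'$ along these open sets. The function $u$ extends smoothly to $W$ by
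\[
u=s-h(s)E(\sigma)\qquad\text{on }\R\times P',
\]
where $E$ is understood to be zero away from the ends of $P'$.

\medskip
\emph{Step 5. Topology.}
On $\R\times P'$ we have $0\le E<1/4$ and $0<h'<1$. Hence $\partial u/\partial s>3/4$ and $u\le s$. Also $u>2$ when $s=3$, so $u\le2$ implies $s\le3$.

On $\mathcal N$, a lower bound for $u$ bounds $s_1,s_2$ from below, by \eqref{uprop}. Since $u$ is increasing in each variable and $u(s,s)\to\infty$ as $s\to\infty$, an upper bound for $u$ bounds $\min\{s_1,s_2\}$ from above. By the definition of $D$ it then bounds both variables from above. Therefore $u:W\to\R$ is a proper surjective submersion.

In $\R\times P'$ the level set $\{u=2\}$ is the graph of a function on $P'$. In the $(s_1,s_2)$-plane it is the curve
\[
(s_1-2)(s_2-2)=5/2,\qquad s_1,s_2>2,
\]
along which $s_2/h(s_1)$ is strictly monotone. This curve meets $D$ in a symmetric open arc $J$, and $\sigma\in(\sigma_0,\sigma_1)$ is a coordinate on the end segment $J\cap D_1$. So $\{u=2\}$ is obtained from $P'$ by attaching $(J\times\Vt)/\hat\iota$ along collars, and it is diffeomorphic to $M$. By Ehresmann's theorem,
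\[
\Omega:=\{u\le2\}\cong(-\infty,0]\times M .
\]

\emph{Step 6. Geometry.}
By Step 5, $\Omega$ is covered by $(-\infty,3]\times P'$ and a subset $\{s_1,s_2\le c\}$ of $\mathcal N$. By Step 3 and Proposition \ref{neckprop}, $g$ is negatively curved, regular and of finite volume on $\Omega$. The function $u$ is proper and $|du|$ is bounded on $\Omega$, so $\Omega$ is complete.

It remains to check that $\Hess u>0$ along $\partial\Omega$. In $\mathcal N$ this is Proposition \ref{neckprop}(4). At the other points of $\partial\Omega$ we have $2\le s\le3$, and $\Hess s\ge2g$ by Proposition \ref{blockprop}(4). At these points the term $hE$ matters only for $\sigma_1\le\sigma\le\sigma_1+1$. There $hE=E(\sigma)\cosh r$ and
\[
g=dr^2+\cosh^2r\,d\sigma^2+\e^2f(\sigma)^2\cosh^2r\,\gamma_1+\e^2\sinh^2r\,\eta_1 .
\]
Since $2\le\sinh r\le3$ and $0<f'/f<2$, formula \eqref{hess} gives
\[
|\Hess(hE)|\le C\bigl(|E|+|E'|+|E''|\bigr)\le C'e^{-\sigma_1}
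\]
with absolute constants $C,C'$. We require in Step 3 that $C'e^{-\sigma_1}<1$. Then $\Hess u\ge g$ along $\partial\Omega$.

Proposition \ref{extend} now gives a regular cusp metric on $\R\times M$. Farrell and Jones \cite{FJ2} proved that the Whitehead group vanishes for the fundamental group of any complete manifold with $K\le0$ that is regular in our sense (they say $A$-regular). This proves Theorem \ref{high}.
\qed

\subsection{Proof of Theorem \ref{main} and the corollaries}

We first record that Theorem \ref{high} applies whenever all pieces have fiber dimension one. Rescale the factor $\R$ in each piece so that the generic fiber has length one. This does not change the affine structure of $V$. On a component of $V$ that is not transverse we have $\iota_*F=F$. There the affine map $\iota$ takes generic fibers to generic fibers, so it preserves lengths in $F$, and the component is matched.

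\begin{proof}[Proof of Theorem \ref{main}]
We use the geometric decomposition, in the form that includes non-orientable manifolds; see \cite{S,Bo}.

Suppose that $M$ is not geometric. Cutting it along disjoint tori and Klein bottles, possibly one-sided, gives a union $\bar P$ of truncated pieces with $p=2$ and $q=1$. Thus $M=\bar P/\iota$ for a smooth free involution $\iota$ of $V=\partial\bar P$. Choose a flat metric on $V/\iota$ and lift it to $V$. Every diffeomorphism between closed flat surfaces is isotopic to an affine one. So the identity of $V$ is isotopic to an affine map $\varphi$ from the original flat structure to the lifted one. The involution $\varphi^{-1}\iota\varphi$ is affine for the original structure, and it gives the same manifold $M$. Hence Theorem \ref{high} applies.

If $M$ is flat, take $dr^2+e^{2r}g_M$. If its geometry is $\HH^2\times\R$, Nil or $\widetilde{\SL}_2(\R)$, the model metric has the form $\gamma+(dy+\alpha)^2$ with $\gamma$ hyperbolic or Euclidean. Isometries preserve both summands, so Corollary \ref{bundles} applies.

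The case of Sol is due to Nguyen Phan \cite{NP}, and we include the short computation. The isometries of $dz^2+e^{2z}dx^2+e^{-2z}dy^2$ preserve $dz^2$. So
\[
dr^2+w^2dz^2+f_+^2dx^2+f_-^2dy^2,\qquad w=1+e^r,\quad f_\pm=e^{r\pm z},
\]
is a metric on $(-\infty,0]\times M$. It is complete, regular and of finite volume, with strictly convex boundary. The $(r,z)$-plane has curvature $-e^r/w<0$. In its orthonormal frame $(\partial_r,\partial_z/w)$,
\[
\frac{\Hess f_\pm}{f_\pm}=\begin{pmatrix}1&\pm w^{-2}\\ \pm w^{-2}&w^{-2}+e^r/w\end{pmatrix}>0,
\qquad\frac{\langle\nabla f_+,\nabla f_-\rangle}{f_+f_-}=1-w^{-2}>0 .
\]
So $K<0$ by \eqref{warp}, and Proposition \ref{extend} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classification}]
The implication (1)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(3) is in \cite{G,AP}. Simplicial volume is additive under gluing along $\pi_1$-injective boundary components with amenable fundamental groups \cite{G,BBF}, and it is positive on hyperbolic pieces. With geometrization this gives (3)$\Rightarrow$(4). Every closed $3$-manifold bounds a compact connected $4$-manifold, so (4)$\Rightarrow$(1) follows from Theorems \ref{main} and \ref{ontaneda}.
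\end{proof}

\begin{proof}[Proof of Corollary \ref{highcor}]
In case (1), and in case (2) when all fiber dimensions are positive, apply Theorem \ref{high} and then Theorem \ref{ontaneda} to $M\sqcup M=\partial(M\times[0,1])$. A piece of fiber dimension zero is hyperbolic. By the additivity just quoted, it makes the simplicial volume of $M$ positive, and then $M$ is not an end.
\end{proof}

\section{Torus bundles that are not ends}

We prove Theorem \ref{obstruction}. The idea is that, deep in such an end, convexity forces the shape of the fibers to be almost constant over the base, which the monodromy does not allow.

Put $A=\Z^m$ and $S=\pi_1(\Sigma)$, so that $\pi_1(M_\rho)=A\rtimes S$. Suppose that $N$ is complete, of finite volume, with $-1\le K<0$, and that one of its ends has a closed neighborhood $U\cong[0,\infty)\times M_\rho$. Let $X$ be the universal cover of $N$, and let $\phi:A\rtimes S\to\pi_1(N)$ be induced by inclusion, with image $G$. For an isometry $g$ we write $d_g(x)=d(x,gx)$. On a CAT(0) space this function is convex and $2$-Lipschitz.

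We need two results of Avramidi and Nguyen Phan.
\begin{itemize}
\item[(a)] The preimage of $U$ in $X$ has no homology in degrees $\ge\lfloor\dim N/2\rfloor$ \cite[Corollary 3]{AP}.
\item[(b)] Suppose an abelian subgroup of $\pi_1(N)$ contains a parabolic isometry. Then its normalizer fixes a point $\xi\in X(\infty)$ such that its centralizer preserves each horosphere at $\xi$ \cite[\S5 and Proposition 10]{AP}.
\end{itemize}

\subsection{The end is horospherical}

\begin{lem}\label{horo}
The map $\phi$ is injective. The group $G$ preserves a Busemann function $b$, it acts cocompactly on $H=\{b=0\}$, and $\{b\le0\}/G$ has finite volume.
\end{lem}

\begin{proof}
As $\pi_1(N)$ is torsion-free, $A\cap\ker\phi$ is a direct summand of $A$. It is $\SL_m(\Z)$-invariant, so it is $0$ or $A$. In the second case the fiber $T^m$ lifts to the preimage of $U$. The lift is non-zero in homology, because the Poincar\'e dual of the zero section of $M_\rho$ takes the value $\pm1$ on the fiber. This contradicts (a), since $m\ge\lfloor(m+3)/2\rfloor$. So we may regard $A$ as a normal subgroup of $G$.

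Since $K<0$, an axial isometry has a unique axis. The group $A$ cannot act freely and properly on a line, so its non-trivial elements are parabolic. Let $b$ be a Busemann function at the point $\xi$ given by (b). Then $g\mapsto b\circ g-b$ is a homomorphism $G\to\R$ which vanishes on the centralizer $Z$ of $A$ in $G$. The group $G/Z\cong\SL_m(\Z)$ has finite abelianization, so $G$ preserves $b$.

Let $\psi_t$ be the unit speed flow toward $\xi$. It commutes with $G$, is $1$-Lipschitz for $t\ge0$, and identifies $X/G$ with $\R\times(H/G)$. In particular $\{b\ge c\}/G$ has infinite volume for all $c$. The set $U$ lifts to a closed non-compact subset of $X/G$ with compact boundary and finite volume, which we also call $U$. So $X/G$ has at least two ends, and this forces $H/G$ to be compact.

It follows that, for suitable $c$ and $c'$,
\[
[c',\infty)\times M_\rho\ \subset\ \{b\le-c\}/G\ \subset\ U .
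\]
This proves the volume assertion. The composite inclusion is a homotopy equivalence and the middle set has fundamental group $G$, so $\phi$ is injective.
\end{proof}

From now on we identify $G$ with $A\rtimes S$.

\subsection{A limit space}

Fix $x_0\in H$ and put $x_t=\psi_tx_0$. Fix a non-principal ultrafilter on the positive integers, and let $X_\infty$ be the ultralimit of $(X,x_t)$. It is a CAT(0) space, and it is proper because $K\ge-1$. Define $j:H\to X_\infty$ by $j(x)=(\psi_tx)_t$. Thus $d(jx,jx')$ is the limit of the non-increasing function $d(\psi_tx,\psi_tx')$.

Let $Y$ be the closure of $j(H)$, and let $y_0=j(x_0)$. This is the space of strong asymptote classes at $\xi$; see \cite{L2}. The group $G$ acts on $Y$ by isometries, and the action is cocompact by Lemma \ref{horo}.

\begin{lem}\label{limit}
The set $Y$ is convex. The fixed set $Y^A$ is non-empty, and $S=G/A$ acts on it properly and cocompactly.
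\end{lem}

\begin{proof}
Let $x,x'\in H$. The midpoint of $\psi_tx$ and $\psi_tx'$ has the form $\psi_{t'}x''$ with $x''\in H$, and $t'\ge t$ because $b$ is convex. The nearest point projection onto $\{b\le-t'\}$ is $1$-Lipschitz. It follows that $jx''$ is within $\frac12d(\psi_tx,\psi_tx')$ of both $jx$ and $jx'$. Letting $t\to\infty$, we see that $Y$ contains the midpoint of $jx$ and $jx'$. Hence $Y$ is convex.

We make two observations. First, since $Y$ is proper, every sequence $h_i\in G$ with $d_{h_i}(y_0)$ bounded has a subsequence for which $h_i^{-1}h_{i+1}\to\mathrm{id}$ in $\Isom(Y)$. Second,
\begin{equation}\label{small}
\text{if $g_i\in G$ and $g_i\to\mathrm{id}$ in $\Isom(Y)$, then $g_i\in A$ for large $i$.}
\end{equation}
Indeed, for large $i$, the element $g_i$ and its conjugates by a fixed finite generating set of $G$ move $y_0$ by less than the Margulis constant. The same then holds at $x_t$ for large $t$. So these elements generate a virtually nilpotent group, whose image in $S$ is cyclic. If the image of $g_i$ were non-trivial, every generator of $S$ would lie in the maximal cyclic subgroup containing it, because that subgroup is malnormal. This is absurd, and \eqref{small} follows.

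The volume of the unit ball about $x_t$ in $X$ is bounded below, whereas the volume of its image in $X/G$ tends to zero. Hence the number of $g\in G$ with $d_g(x_t)\le2$ tends to infinity. All of them satisfy $d_g(y_0)\le2$. By the two observations, there are non-zero $w_i\in A$ with $w_i\to\mathrm{id}$ in $\Isom(Y)$.

Passing to a subsequence, assume that the $l$-th coordinate $n_i$ of $w_i$ is non-zero for a fixed $l$. Choose $l'\ne l$. Taking the commutator with an element of $G$ that acts on $A$ as an elementary matrix, we get $n_ie_{l'}\to\mathrm{id}$. A cyclic subgroup of a locally compact group is either infinite and discrete, or relatively compact. So $e_{l'}$ generates a relatively compact subgroup of $\Isom(Y)$. The basis vectors of $A$ commute and are conjugate in $G$, so $A$ has bounded orbits, and $Y^A\ne\emptyset$.

The set $Y^A$ is closed, convex and $G$-invariant, so $S$ acts on it cocompactly. If this action were not proper, the first observation would give a sequence in $G\setminus A$ tending to the identity, contrary to \eqref{small}.
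\end{proof}

\begin{lem}\label{almost}
There is a constant $C$ with the following property. For each $g\in G$, and for almost all $t$ with respect to the ultrafilter,
\[
d_w(gx_t)\le d_w(x_t)+C\qquad\text{for all }w\in A .
\]
\end{lem}

\begin{proof}
By Lemma \ref{limit}, $Y^A$ is quasi-isometric to $S$, so it is $\delta$-hyperbolic for some $\delta$. Since $\SL_m(\Z)$ has torsion, there is a non-trivial $z\in\ker\rho$. It has an axis in $Y^A$; see \cite{BH}. Fix a point $y_1$ on this axis and put $\Delta=d(y_0,y_1)$.

Given $g$, the element $z_g=gzg^{-1}$ centralizes $A$ and has an axis through $gy_1$. The distance from $z_g^{\pm n}y_1$ to the point $z_g^{\pm n}gy_1$ of this axis does not depend on $n$. By thinness of quadrilaterals, for large $n$ the segment $[z_g^{-n}y_1,z_g^ny_1]$ passes within $2\delta$ of $gy_1$. Hence $[z_g^{-n}y_0,z_g^ny_0]$ passes within $2\delta+2\Delta$ of $gy_0$.

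Fix such an $n$. For almost all $t$, the segment $[z_g^{-n}x_t,z_g^nx_t]$ in $X$ passes within $2\delta+2\Delta+1$ of $gx_t$. For every $w\in A$, the convex function $d_w$ takes the value $d_w(x_t)$ at both endpoints of this segment. So we may take $C=2(2\delta+2\Delta+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{obstruction}}

Put $R=d_{e_1}(x_0)>0$. By volume comparison there is an integer $n$ such that no ball of radius $R+C$ in $X$ contains $n+1$ points with mutual distances greater than $R$. By Lemma \ref{almost} and the surjectivity of $\rho$, there is a $t$ such that
\begin{equation}\label{shear}
d_{w+2iw_le_{l'}}(x_t)\le d_w(x_t)+C
\end{equation}
for all $w=(w_1,\dots,w_m)\in A$, all $l\ne l'$ and all $0\le i\le n$. Indeed, only finitely many matrices are involved, and $d_{g^{-1}wg}(x_t)=d_w(gx_t)$.

The set $\mathcal B=\{w\in A:d_w(x_t)\le R\}$ is finite and contains $e_1$. Choose $w\in\mathcal B$ and $l$ so that $|w_l|$ is as large as possible, and choose $l'\ne l$. By \eqref{shear}, the $n+1$ elements
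\[
w+2iw_le_{l'},\qquad0\le i\le n,
\]
move $x_t$ by at most $R+C$. The difference of any two of them has a coordinate of absolute value at least $2|w_l|>|w_l|$, so it is not in $\mathcal B$. Thus they send $x_t$ to $n+1$ points with mutual distances greater than $R$. This contradicts the choice of $n$.
\qed

\section{Questions}

\subsection{Partially overlapping fibers}
Theorems \ref{high} and \ref{obstruction} do not classify the high dimensional graph manifolds that appear as ends. In particular, our neck is not available when $F\cap\iota_*F$ is neither zero nor all of $F$. Is there a criterion in terms of the gluing matrices?

\subsection{Torus bundles}
Does a $T^2$-bundle over a closed surface of genus at least two fail to be an end as soon as its monodromy group contains an Anosov matrix?

\end{document}
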